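\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cC}{\mathcal C}
\newcommand{\Kb}{\overline K}
\newcommand{\Lb}{\overline\Lambda}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Hu}{Hu}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}

\begin{document}

\noindent{\large\bf Semistable Reduction over Bases of Any Dimension\\ in Large Characteristic}

\setcounter{section}{-1}
\begin{center}
Claude\\
Autonomous unpublished manuscript
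\end{center}
\section{INTRODUCTION}

\subsection{Statement}
Abramovich and de Jong \cite{adj} used fibrations in curves to prove that a variety of characteristic 0 has a nonsingular modification on which a given closed subset becomes a strict normal crossings divisor. We extend their theorem from varieties to morphisms, and to all residue characteristics above a bound that depends on dimensions only. For $n\ge1$ and $b\ge0$ put
$$P(n,b)=(4n+2b+1)\Big(2+\frac{b+1}{n}\Big)^{n}(n+2)!\,.$$

\begin{thm}\label{main}
Let $R$ be an excellent ring of dimension at most $2$, for instance a field or $\ZZ$. Let $X\to B$ be a dominant morphism of integral separated $R$-schemes of finite type, with geometrically integral generic fiber of dimension $n\ge1$. Let $Z\subset X$ be a proper closed subset.

Suppose that every residue characteristic of $B$ is $0$ or exceeds $P(n,\dim B)$. Then there are a projective alteration $B_1\to B$, a projective modification $X_1$ of the main component of $X\times_BB_1$, and divisors $\partial X_1$, $\partial B_1$, such that
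\begin{enumerate}
\item $X_1$ and $B_1$ are regular and quasi-projective over $R$, and $\partial X_1$ and $\partial B_1$ have strict normal crossings;
\item $(X_1,\partial X_1)\to(B_1,\partial B_1)$ is semistable;
\item the preimage of $Z$ is a union of components of $\partial X_1$.
\end{enumerate}
More generally, let $b\ge0$. If every residue characteristic is $0$ or exceeds $P(n,b)$, the same holds over an open subset of $B$ containing all points of codimension at most $b$.
\end{thm}

\begin{rem}
With $d=n+\dim B$ we have $P(n,\dim B)\le 2^{d+3}(d+3)!$. When $B$ is the spectrum of an algebraically closed field of characteristic 0, we recover \cite[Theorem 0.1]{adj}. For general $B$ the theorem proves, in the stated characteristics, the semistable reduction conjecture of Abramovich and Karu (\cite[Conjecture 0.2]{ak}, \cite[Conjecture 1.1]{alt}).
\end{rem}

\begin{rem}
The conjecture was proved for $n=1$ by de Jong \cite{dj}, and in characteristic 0 by Adiprasito, Liu and Temkin \cite{alt}, following \cite{ak}. In other characteristics Gabber \cite[X]{it} and Temkin \cite{tem} obtain log smooth morphisms, but they alter $X$ instead of modifying it. Saito \cite{sai} treats towers of curves over a discrete valuation ring, in characteristic large compared with the tower.

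For $B$ a point, the bounds on the characteristic in \cite{adj} and \cite{bgmw} depend on degrees. Perry and Schreieder \cite{ps} have recently sketched a proof of resolution with a bound depending only on the dimension. They also report an anonymous Lean project containing resolution in every characteristic. We use neither work, and claim no priority for that case.

Resolving $X$ does not give Theorem \ref{main}, because fibers can have multiplicities divisible by the characteristic. When $\dim B\ge2$ it is also not enough to treat the valuations of $B$ one at a time, because the resulting models do not glue.
\end{rem}

\subsection{Structure of the proof}
\begin{enumerate}
\item We map the generic fiber to a projective space $\PP(V)$ so that the Chow and Hurwitz forms of the image satisfy a stability condition with constant $(n+2)!$. This is Albanese's method of projection from singular points (see \cite{kol}), applied to the forms.
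\item Invariant theory extends $V$ to a vector bundle on an alteration of $B$, and bounds the multiplicities of the forms in all fibers at once. The idea that stability bounds multiplicities is Mumford's \cite{mum}.
\item A single projection to $\PP^n$ then has bounded local degrees over all of $B$. It is therefore tame, and so is its branch divisor over $\PP^{n-1}$.
\item We apply induction to $\PP^{n-1}$, as in Jung's method and in Bogomolov--Pantev \cite{bp}. The quotient step of \cite{adj} is done with Gabber's modification theorem, as in \cite{it,tem}.
\item The polyhedral theorem of \cite{alt} takes us from log smooth to semistable.
\end{enumerate}

\subsection{What we do not show}
\subsubsection{Small characteristic}
The full conjecture has no hypothesis on the characteristic, and we do not prove it. Our local degrees are bounded in a way that does not involve $p$. For small $p$ this does not exclude wild ramification.

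\subsubsection{A bound in terms of $n$ alone}
For fixed $n$ our bound is polynomial in $\dim B$. The dimension of $B$ enters only in \ref{choice}, where one projection has to serve all fibers. We do not know how to remove it, except by discarding a subset of large codimension.

\subsubsection{The smooth locus}
The construction is not canonical. Like that of \cite{adj}, it modifies the generic fiber even where that fiber is smooth.

\subsection{Terminology}
A {\bf modification} is a proper birational morphism of integral schemes. An {\bf alteration} is a proper, dominant, generically finite one. The {\bf main component} of $X\times_BB_1$ is the closure of its generic fiber over $B_1$.

A pair $(M,\partial M)$ is {\bf toroidal} if it is log regular in the sense of Kato \cite{kato}. Its {\bf interior} is $M\setminus\partial M$. A function invertible on the interior is locally a monomial times a unit. A {\bf log blowup} is the normalized blowup of a monomial fractional ideal, and is log \'etale. Log blowups make any toroidal pair regular with strict normal crossings boundary \cite[VIII, \S3]{it}.

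A morphism $(X,\partial X)\to(B,\partial B)$ of regular pairs is {\bf semistable} if, \'etale locally, $X$ is smooth over
$$\Spec\ \cO_B[x_{ij},y_k]\big/\big(\textstyle\prod_jx_{ij}-t_i\big).$$
Here the $t_i$ define the components of $\partial B$, and the $x_{ij}$ and $y_k$ define those of $\partial X$. A map of regular conical complexes is {\bf semistable} if it sends the primitive generator of each ray to $0$ or to the primitive generator of a ray.

Let $K$ be the function field of $B$. A finite extension $L'/L$ of fields containing $K$ is {\bf tame} if it is separable and, for every valuation of $\overline L$ centered on $B$, the wild inertia group fixes each $L$-embedding of $L'$ in $\overline L$. Tameness is preserved by subextensions, composita, Galois closures, towers and base change. An extension is tame if its degree is smaller than every positive residue characteristic.

We regard $V$ as the space of linear forms on $\PP(V)$, and write $V_y$ for the forms vanishing at $y$. Points of finite schemes are counted with multiplicity.

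We quote three theorems.

\begin{thm}[de Jong \cite{dj}; see {\cite[Theorem 1.2.5]{tem}}]\label{dejong}
An integral $R$-scheme of finite type has a regular projective alteration on which a given proper closed subset pulls back to a strict normal crossings divisor.
\end{thm}

\begin{thm}[Gabber, {\cite[X, Theorem 1.1]{it}}]\label{gabber}
Let $(M,\partial M)\to(B,\partial B)$ be a log smooth morphism of separated noetherian quasi-excellent toroidal pairs. Let a finite group $G$ act on $(M,\partial M)$ over $B$, freely on the interior, with inertia groups of order prime to the residue characteristics. Then there is an equivariant projective modification $h:M'\to M$ such that $(M'/G,\,h^{-1}(\partial M)/G)$ is log smooth over $(B,\partial B)$.
\end{thm}

\begin{thm}[{\cite[Theorem 2.7]{alt}}]\label{polyhedral}
For any map $\Sigma\to\Xi$ of conical complexes there are a projective subdivision of $\Xi$ followed by a passage to sublattices of finite index, $\Xi'\to\Xi$, and a projective subdivision $\Sigma'$ of $\Sigma\times_\Xi\Xi'$, such that $\Sigma'\to\Xi'$ is semistable.
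\end{thm}

\section{The proof}

\subsection{Reduction steps}
We prove the last assertion of Theorem \ref{main}. The first is the case $b=\dim B$. Put
$$N=(n+2)!,\qquad c=2n+b,\qquad P=P(n,b)=(2c+1)\Big(\frac{c+1}{n}\Big)^nN.$$
The letter $p$ denotes any positive residue characteristic of $B$, so $p>P$. By Chow's lemma we may assume that $B$ is quasi-projective over $R$.

To {\em replace $B$} will mean to pass to an open subset containing all points of codimension $\le b$, and then to a projective alteration, extending $K$ accordingly. By the dimension formula, an alteration sends points of codimension $>b$ to points of codimension $>b$. So finitely many replacements can be combined into one, after further shrinking. In particular, any finite amount of data over $\Kb$ may be assumed defined over $K$.

\begin{dfn}
Let $U$ be a geometrically integral $K$-variety. A {\bf model} of $U$ is a projective log smooth morphism $(M,\partial M)\to(B,\partial B)$, together with a birational morphism $(M\setminus\partial M)_K\to U$. Here $M$ is integral, $B$ is regular and $\partial B$ has strict normal crossings.
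\end{dfn}

Most of the work goes into the following statement.

\begin{thm}\label{models}
After replacing $B$, every geometrically integral $K$-variety $U$ of dimension $n$ has a model.
\end{thm}

We use induction on $n$. This is allowed because $P(n,b)$ increases with $n$. The case $n=0$ is Theorem \ref{dejong}. Models have two permanence properties.

\begin{enumerate}
\item[\bf a.] {\em A model persists when we replace $B$ and enlarge $\partial B$.} Use Theorem \ref{dejong} and take the saturated base change. It is log smooth, hence toroidal, and its interior is irreducible. Consequently we may assume that any given units, morphisms or finite \'etale covers on the generic fiber of the interior extend to the whole interior.
\item[\bf b.] {\em Let $U'\to U$ be a finite \'etale cover of geometrically integral varieties, with tame function field extension. Then a model of $U$ gives a model of $U'$.} Extend the cover to the interior by {\bf a}, make $M$ regular with strict normal crossings boundary, and normalize in $K(U')$. By Abhyankar's lemma \cite[XIII, \S5]{sga} the result is Kummer log \'etale over $M$. If the cover is Galois, its inertia groups have order prime to the residue characteristics.
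\end{enumerate}

\subsection{Chow and Hurwitz forms}
Let $Y\subset\PP(V)$ be a variety of dimension $n$ over $\Kb$. Let $D\subset Y$ be a reduced closed subset of pure dimension $n-1$. Let $\widehat Y$ be the Nash blowup of $Y$, that is, the closure of its tangent spaces in the bundle of $n$-planes tangent to $\PP(V)$.

For a tuple $g=(g_0,\dots,g_n)$ of forms of equal degree, the Jacobian
$$J(g)=\sum_i(-1)^ig_i\,dg_0\wedge\dots\wedge\widehat{dg_i}\wedge\dots\wedge dg_n$$
is a section of a line bundle on this bundle of $n$-planes. Define
\begin{align*}
W_1(g)&=\{g_1=\dots=g_n=0\}\subset Y,\\
W_2(g)&=\{g_1=\dots=g_{n-1}=0\}\subset D,\\
W_3(g)&=\{g_1=\dots=g_{n-1}=J(g)=0\}\subset\widehat Y.
\end{align*}
For a general tuple $l$ of linear forms these schemes are finite and avoid any given nowhere dense closed subsets. The scheme $W_3(l)$ is the ramification scheme of $l_n/l_0$ on the curve $l_1=\dots=l_{n-1}=0$.

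Let $\Ch_Y(l_0,\dots,l_n)$ and $\Ch_D(l_1,\dots,l_n)$ be the Chow forms. The {\bf Hurwitz form} $\Hu_Y(l_1,\dots,l_n)$ (compare \cite{stu}) is an equation for the push-forward to $V^n$ of the irreducible cycle
$$\{l_1=\dots=l_n=0,\ dl_1\wedge\dots\wedge dl_n=0\}\subset\widehat Y\times V^n.$$
Each of the three forms is invariant under unimodular changes of its arguments. For general $l$, the projection formula gives, up to nonzero constants,
\begin{equation}\label{product}
\begin{aligned}
\Ch_Y(l'-sl_0,l_1,\dots,l_n)&=\textstyle\prod_{q\in W_1(l)}(l'-sl_0)(q),\\
\Ch_D(l_1,\dots,l_{n-1},l_n-sl_0)&=\textstyle\prod_{q\in W_2(l)}(l_n-sl_0)(q),\\
\Hu_Y(l_1,\dots,l_{n-1},l_n-sl_0)&=\textstyle\prod_{q\in W_3(l)}(l_n-sl_0)(q).
\end{aligned}
\end{equation}
Here $s$ is a variable and $l'$ is any linear form.

For a polynomial $\Phi$ on $V^r$, let $\mult_y\Phi$ be its order of vanishing along $(V_y)^r$.

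Let $O$ be a nontrivial valuation ring whose fraction field is algebraically closed and contains $\Kb$. Let $\Lambda$ be an $O$-lattice in the scalar extension of $V$, with reduction $\Lb$. The {\bf reduction} $\overline\Phi$ is obtained by scaling $\Phi$ to be primitive on $\Lambda^r$ and then reducing. By Gauss's lemma, reduction is multiplicative. The lifts of an element of $\Lb$ are Zariski dense, so we can always choose general lifts.

\begin{lem}\label{count}
Let $y\in\PP(\Lb)$. Let $\bar l_0\in\Lb$ and $\bar l_1,\dots,\bar l_n\in\Lb_y$ be general, and let $l$ be a general lift. Then the numbers of points of $W_1(l)$, $W_2(l)$, $W_3(l)$ specializing to $y$ are at most $\mult_y\overline{\Ch}_Y$, $\mult_y\overline{\Ch}_D$, $\mult_y\overline{\Hu}_Y$ respectively.
\end{lem}

\begin{proof}
Let $\Phi$ be $\Ch_D$ or $\Hu_Y$. For general constants $a_i$, the number $\mult_y\overline\Phi$ is the order at $s=0$ of
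$$\overline\Phi(\bar l_1-sa_1\bar l_0,\dots,\bar l_n-sa_n\bar l_0).$$
By unimodular invariance we may take $(a_1,\dots,a_n)=(0,\dots,0,1)$. Now reduce (\ref{product}). Every point specializing to $y$ contributes a factor $s$. The same argument applies to $\Ch_Y$, with $\bar l'$ general in $\Lb_y$.
\end{proof}

Let $x_1,\dots,x_v$ be an ordered basis of $V^*$. A monomial on $V^r$ has a multidegree $(\alpha_1,\dots,\alpha_v)$, where $\alpha_i$ is its total degree in the $r$ copies of $x_i$. The {\bf leading multidegree} of $\Phi\ne0$ is the lexicographically least multidegree that occurs in $\Phi$. It is additive under products. If $\ker x_1=V_y$, its first entry is $\mult_y\Phi$.

\begin{dfn}
The polynomial $\Phi$ is {\bf bounded} if, for every ordered basis, its leading multidegree satisfies $\alpha_1+\dots+\alpha_i<Ni$ for $1\le i\le v$.
\end{dfn}

\subsection{A bounded image of the generic fiber}
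In this subsection we work over $\Kb$. Let $F$ be the function field of $U$.

\begin{prp}\label{albanese}
There are $D\subset Y\subset\PP(V)$ as above, and an inclusion $\Kb(Y)\subset F$ of degree less than $N$, with the following properties. Let $\psi:\widetilde Y\to Y$ be the normalization in $F$.
\begin{enumerate}
\item Away from $\psi^{-1}(D)$ and a closed subset of codimension $\ge2$, the variety $\widetilde Y$ is a smooth open subset of $U$ on which $\psi$ is unramified.
\item The least common multiple $\Delta_Y$ of $\Ch_Y$, $\Ch_D$ and $\Hu_Y$ is a bounded polynomial on $V^{n+1}$.
\end{enumerate}
\end{prp}

\begin{proof}
{\em Step 1: the choice of $V$.} Choose a normal projective variety $X_0$ with function field $F$, a very ample line bundle $A$, and a section $z$ of some power $A^a$. Arrange that the complement of the reduced zero set $Z_0$ of $z$ is a smooth open subset of $U$.

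Embed $X_0$ by $V_0=H^0(A^m)$ with $m$ large. Put $\delta=m^n(A^n)$ and
$$\Delta=\Ch_{X_0}\Ch_{Z_0}\Hu_{X_0}.$$
For linear $l$, the Jacobian $J(l)$ is a section of $A^{m(n+1)}$ twisted by a line bundle on $\widehat X_0$ that does not depend on $m$. So $\Hu_{X_0}$ has degree $(n+1)\delta+O(m^{n-1})$ in each of its $n$ arguments. Hence
$$\deg\Delta=(n+1)^2\delta+O(m^{n-1}),\qquad v_0:=\dim V_0=\delta/n!+O(m^{n-1}).$$

Choose an ordered basis $x_1,\dots,x_{v_0}$ of $V_0^*$ and an index $j\ge0$ that maximize $\alpha_1+\dots+\alpha_j-Nj$, where $\alpha$ is the leading multidegree of $\Delta$. Among all maximizing choices take one with $j$ largest. Let $e_i$ be the dual basis, and let $V$ be the span of the $e_i$ with $i>j$.

The maximum is nonnegative, so $Nj\le\deg\Delta$. Therefore
$$\dim V\ \ge\ v_0-\frac{\deg\Delta}{N}\ =\ \frac{(n+1)\delta}{N}+O(m^{n-1})\ >\ \frac\delta N+n .$$

Let $Y\subset\PP(V)$ be the closed image of $X_0$. It is nondegenerate, so $\deg Y\ge\dim V-n>\delta/N$. If $\dim Y<n$, then cutting $X_0$ by general members of $|A|$ gives $\deg Y\le m^{n-1}(A^n)$, which is impossible for large $m$. Thus $\dim Y=n$. From $\deg\psi\cdot\deg Y\le\delta$ we get $\deg\psi<N$. In particular $\psi$ is separable.

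Call a prime divisor $E\subset\widetilde Y$ {\em good} if it is also a divisor of $X_0\setminus Z_0$ and $\psi$ is unramified at its generic point. All but finitely many prime divisors are good. Let $D$ be the union of the images of the others. Then (1) holds.

{\em Step 2: a degeneration.} Choose integers $\lambda_1\gg\dots\gg\lambda_j>0$. Let $\Lambda$ be the $\Kb[[u]]$-lattice spanned by $V$ and the $u^{\lambda_i}e_i$ for $i\le j$. Then $V$ is a direct summand of $\Lb$, and we regard $\PP(V)$ as a subspace of $\PP(\Lb)$. The reduction $\overline\Delta$ is the sum of the terms of $\Delta$ whose multidegree begins with $\alpha_1,\dots,\alpha_j$.

Change the last $v_0-j$ coordinates linearly among themselves. The leading multidegree of $\Delta$ becomes $(\alpha_1,\dots,\alpha_j,\beta_1,\beta_2,\dots)$, where $\beta$ is the leading multidegree of $\overline\Delta$ in the new coordinates on $V$. By the choice of $j$, we have $\beta_1+\dots+\beta_i<Ni$ for all $i\ge1$. This has two consequences:
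\begin{itemize}
\item $\mult_y\overline\Delta<N$ for every $y\in\PP(V)$;
\item every polynomial on $V^{n+1}$ that divides $\overline\Delta$ is bounded.
\end{itemize}
It remains to prove that $\Ch_Y$, $\Hu_Y$ and $\Ch_D$ each divide $\overline\Delta$.

{\em Step 3: $\Ch_Y$ and $\Hu_Y$.} The flat limit of $X_0$ in $\PP(\Lb)$ contains $Y$. So $\Ch_Y$ divides $\overline{\Ch}_{X_0}$.

Let $\bar l\in\Lb^{n+1}$ be general, with general lift $l$. A point $q$ of the scheme $W_3(\bar l)$ for $Y$ is the image of a smooth point $\tilde q\in X_0$ at which $X_0\dashrightarrow Y$ is defined and \'etale. Near $\tilde q$, the $n$ equations of $W_3(l)$ on $X_0$ reduce modulo $u$ to the pullbacks of those of $W_3(\bar l)$. So the number of points of $W_3(l)$ specializing to $\tilde q$ equals the multiplicity of $q$.

By (\ref{product}), $\Hu_Y$ divides $\overline{\Hu}_{X_0}$ on the general line $(\bar l_1,\dots,\bar l_{n-1},\bar l_n-s\bar l_0)$. Every irreducible factor of $\Hu_Y$ involves the last argument. Hence $\Hu_Y$ divides $\overline{\Hu}_{X_0}$.

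{\em Step 4: $\Ch_D$.} Let $E\subset\widetilde Y$ be a prime divisor such that the irreducible form $\Ch_{\psi(E)}$ does not divide $\Psi=\overline{\Hu}_{X_0}\overline{\Ch}_{Z_0}$. We must show that $E$ is good.

Fix $h\in V_0$ not vanishing at the center of $E$ on $X_0$. Let $x\in E$ be general and put $y=\psi(x)$. Choose $\bar l$ and $l$ as in Lemma \ref{count}. Then $(\bar l_1,\dots,\bar l_n)$ is a general zero of $\Ch_{\psi(E)}$, so $\Psi$ does not vanish there.

The map $E\to\psi(E)$ has degree less than $N$, so it is separable. Therefore $\bar l_1=\dots=\bar l_{n-1}=0$ defines near $x$ a smooth curve $C\subset\widetilde Y$ transverse to $E$. These $n-1$ forms are general. So the generic point of $C$ lies in $X_0\setminus Z_0$, outside the base locus of $V$.

The equations $l_1=\dots=l_{n-1}=0$ define a smooth curve $C_u$ in $X_0$ over $\Kb((u))$. The forms $\bar l_0,\dots,\bar l_n$ have no common zero on the flat limit of $X_0$. So $\tau=l_n/l_0$ is a finite morphism from the closure of $C_u$ in $\PP(\Lambda)$ to $\PP^1$. Let $\cC$ be the normalization of this closure, taken after a finite extension of $\Kb[[u]]$ that makes the special fiber reduced \cite{epp}. One component of the special fiber is birational to $C$. The point $x$ gives a point $x'$ on that component, lying over $y$, with $\tau(x')=0$.

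We claim that $\tau:\cC\to\PP^1$ is \'etale at $x'$. By Lemma \ref{count} and Step 2, its local degree at $x'$ is less than $N$. So it is separable, and hence generically \'etale, on each vertical component through $x'$. Since $\Psi(\bar l_1,\dots,\bar l_n)\ne0$, formula (\ref{product}) shows that no ramification point of $\tau|_{C_u}$, and no point of $C_u\cap Z_0$, specializes to $\tau=0$. The claim now follows from purity of the branch locus.

Thus the special fiber of $\cC$ at $x'$ is $C$, and $\tau$ is a local coordinate on it. Hence $\psi$ is unramified at $x$.

Finally, $h/l_0$ and $h^a/z^m$ have no polar divisor through $x'$. So their restrictions to $C$ are regular at $x$. As $x$ is general in $E$, the functions $h/\bar l_0$ and $h^a/z^m$ have no pole along $E$. It follows that the center of $E$ on $X_0$ lies neither in $Z_0$ nor in the base locus of $V$. The center therefore maps onto $\psi(E)$, so it is a divisor. Hence $E$ is good.
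\end{proof}

\subsection{Bounding all fibers at once}
We may assume that $V$, $Y$, $D$ and $\psi$ are defined over $K$.

\begin{prp}\label{git}
After replacing $B$, there is a vector bundle $\cV$ with generic fiber $V$ and the following property. For every valuation ring $O$ centered on $B$ and every $y$, the reduction of $\Delta_Y$ with respect to $\cV\otimes O$ satisfies $\mult_y\overline\Delta_Y\le N$.
\end{prp}

\begin{proof}
Let $v=\dim V$ and fix coordinates $x_1,\dots,x_v$ on $V$. Boundedness gives $\deg\Delta_Y<Nv$. Introduce $v$ more vector variables $w_i$ and put
$$\Delta^+=\Delta_Y\cdot\Big(\sum_ix_i(w_i)\Big)^{Nv-\deg\Delta_Y}.$$
This is a point of the projective space $\Pi$ of polynomials of degree $Nv$ on $V^{n+1+v}$. The space $\Pi$ and its $\SL_v$-action are defined over $\ZZ$.

The point $\Delta^+$ is stable. To see this, take any basis and weights $\lambda_1\ge\dots\ge\lambda_v=0$, not all zero. The second factor contains a monomial of weight $0$. The leading multidegree $\alpha$ of $\Delta_Y$ has weight
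$$\sum_i\alpha_i\lambda_i=\sum_{i<v}(\lambda_i-\lambda_{i+1})(\alpha_1+\dots+\alpha_i)<N\sum_i\lambda_i .$$
This is the Hilbert--Mumford criterion. The same criterion, with weights $(1,0,\dots,0)$, shows that every semistable point of $\Pi$ has $\mult_y\le N$ for all $y$.

Next we get rid of strictly semistable points, by a standard device. Polarize $\Pi\times\mathrm{Fl}$, where $\mathrm{Fl}$ is the variety of full flags, by $\cO(1)$ and a small regular dominant rational weight $\chi$. For a maximal torus, the weight polytope of a point $(\xi,\phi)$ is the sum of two polytopes. The first has vertices among the weights of $\Pi$, and the second has vertices in the Weyl orbit of $\chi$. Only finitely many polytopes of the first kind are possible, in all characteristics together. So for small $\chi$, stability of $\xi$ implies stability of $(\xi,\phi)$, and semistability of $(\xi,\phi)$ implies semistability of $\xi$.

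Suppose that $(\xi,\phi)$ is strictly semistable. Then, for some maximal torus, $0$ lies on the face where a nonzero cocharacter $\lambda$ is minimal. That face lies in $\mu+w\chi+S$. Here $\mu$ is a weight of $\Pi$, $w$ is in the Weyl group, and $S$ is spanned by those roots and differences of weights that are orthogonal to $\lambda$. There are finitely many such triples $(\mu,w,S)$, and each $S$ is a proper subspace. So this does not happen for general $\chi$.

Let $Q\subset\Pi\times\mathrm{Fl}$ be the semistable locus over $\ZZ$. It has a projective quotient \cite{ses}, and its stabilizers are finite. So the stack $[Q/\SL_v]$ is proper over $\ZZ$ (see \cite[Theorem 8.3.2]{alp}). By \cite[Theorem 2.7]{ehkv} it has a finite surjective cover by a scheme.

Therefore the $K$-point given by $\Delta^+$ and any flag extends to a morphism from an alteration of $B$ to $[Q/\SL_v]$. Let $\cV$ be the associated vector bundle. All reductions of $\Delta^+$ are semistable, and $\overline\Delta_Y$ divides $\overline{\Delta^+}$.
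\end{proof}

\subsection{A tame projection}
By \cite{rg} we may assume that the closures of $Y$, $D$ and $\widehat Y$, in $\PP(\cV)$ and in its bundle of tangent $n$-planes, are flat over $B$. Their fibers then have dimensions $n$, $n-1$ and $n$. Denote the first closure by $\cY$. We may also assume that $B$ is normal.

Put $\kappa=c+1$, and let $T$ be the total space of $(\Sym^\kappa\cV)^{n+1}$. The equations of $W_i(g)$, imposed on the three closures, define proper $T$-schemes $W_i$. Let $T_i^\circ\subset T$ be the open set over which $W_i$ is finite and flat. It contains every $g$ in the generic fiber of $T\to B$ for which $W_i(g)$ is finite and lies over the smooth locus of $Y$ (of $D$, if $i=2$). Indeed, such a $W_i(g)$ is a complete intersection in a smooth variety.

\subsubsection{Local degrees}
Let $(g,y)$ be a geometric point of $T\times_B\PP(\cV)$. Put $\nu_i(g,y)=\infty$ if $y$ is a nonisolated point of the image of $W_i(g)$.

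Otherwise pass to the strict henselization of $T$ at $g$. There the image of $W_i$ is the disjoint union of a finite local scheme through $y$ (empty if $y$ is not in the image) and a remainder. Let $W'$ be the corresponding summand of $W_i$. Since $T$ is normal, the preimage of $T_i^\circ$ is connected. So $W'$ has constant degree over it, and we call this degree $\nu_i(g,y)$. We need two properties.

\begin{enumerate}
\item[\bf c.] {\em Let $O$ be a valuation ring with algebraically closed fraction field. Let $\tilde g\in T(O)$ reduce to $g$ and have generic point in $T_i^\circ$. If $\nu_i(g,y)$ is finite, it is the number of points of the generic fiber of $W_i(\tilde g)$ that specialize to $y$.} This holds because $\tilde g$ factors through the strict henselization.
\item[\bf d.] {\em The function $\nu_i$ is upper semicontinuous.} The splitting already exists over an \'etale neighborhood of $g$. At every point of its finite part, $\nu_i$ is at most the degree of $W'$.
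\end{enumerate}

\subsubsection{Large local degree is rare}

\begin{prp}\label{rare}
Let $\beta$ be a geometric point of $B$, let $y\in\PP(\cV_\beta)$, and let $i\in\{1,2,3\}$. Then the closed set $\{g:\nu_i(g,y)>P\}$ has codimension greater than $c$ in $T_\beta$.
\end{prp}

\begin{proof}
Choose a nontrivial valuation ring $O$, centered at $\beta$, whose fraction field is algebraically closed and contains $K$. We may assume that its residue field is the field of $\beta$.

The set in question is invariant under scaling each $g_a$, and each locus $g_a=0$ has codimension $>c$. So a component of codimension $\le c$ would define a subvariety of a product of $n+1$ projective spaces. Its class would contain, with positive coefficient, a monomial $h_0^{I_0}\cdots h_n^{I_n}$ in the hyperplane classes, with $\sum I_a\le c$. It would then meet every product $\Theta_0\times\dots\times\Theta_n$ of complete subvarieties with $\dim\Theta_a=I_a$. We construct such a product on which $\nu_i\le P$.

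{\em The test family.} Take a general linear form $l_0$, and general linear forms $l_n$ and $l_{aj}$ vanishing at $y$. For $1\le a\le n-1$, let $\Theta_a$ consist of the forms
$$l_0^{\kappa-I_a}\prod_{j=1}^{I_a}(s_jl_{aj}+s_j'l_0),\qquad (s_j:s_j')\in\PP^1 .$$
Let $\Theta_0$ be the linear span of the $l_0^{\kappa-e}l_n^e$ with $0\le e\le I_0$. Let $\Theta_n$ be their linear span for $I_0<e\le I_0+I_n+1$.

Let $g$ belong to the product. Near $y$, each $g_a$ with $1\le a\le n-1$ is a unit times a product of $k_a\le I_a$ distinct forms $l_{aj}$. We may assume that all $k_a\ge1$, since otherwise $\nu_i(g,y)=0$.

Put $\tau=l_n/l_0$. The functions $g_0/l_0^\kappa$ and $g_n/l_0^\kappa$ are polynomials in $\tau$. Their orders $e$ and $e'$ at $\tau=0$ satisfy $e\le I_0<e'\le c+1<p$. So their Wronskian $w$ has order $e+e'-1\le2I_0+I_n$.

Choose one linear factor $m_a$ of each $g_a$, for $1\le a\le n-1$. Regard $w$ as a binary form of degree $2\kappa-2$ in $l_0,l_n$. The Leibniz rule gives, modulo $m_1,\dots,m_{n-1}$,
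\begin{equation}\label{leibniz}
J(g)\equiv w\cdot\prod_{a=1}^{n-1}\frac{g_a}{m_a}\cdot J(l_0,m_1,\dots,m_{n-1},l_n).
\end{equation}

{\em Finiteness of $\nu_i$.} General linear forms through $y$ cut the fibers of the first two closures properly. This settles $W_1$ and $W_2$, and also the first two factors of (\ref{leibniz}).

For the last factor, consider a tangent $n$-plane at a point $y'\ne y$. Requiring $m_1,\dots,m_{n-1}$ to vanish at $y'$ imposes $n-1$ conditions. The forms vanishing at both $y$ and $y'$ give at least $n-1$ independent differentials on the plane. Also $l_n$ can be chosen nonzero at $y'$, and $l_0$ is arbitrary. So the vanishing of $J(l_0,m_1,\dots,m_{n-1},l_n)$ is one further condition. The fiber of the third closure has dimension $n$. Hence for general forms there are only finitely many solutions not lying over $y$.

{\em The bound.} Lift $g$ to $O$ as follows. For $1\le a\le n-1$, lift each of the $\kappa$ linear factors of $g_a$ separately and generally. Lift $g_0$ and $g_n$ to binary forms in general lifts of $l_0$ and $l_n$. Identity (\ref{leibniz}) holds for the lift $\tilde g$ as well.

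The generic fibers of the $W_i(\tilde g)$ are finite and lie over the smooth loci. By additivity of intersection multiplicities, each is a sum of zero-cycles $W_1$, $W_2$ or $W_3$ of general tuples of linear forms. A summand contributes nothing at $y$ unless all the linear forms that cut it out reduce to forms vanishing at $y$. In that case it contributes at most $N$, by Lemma \ref{count} and Proposition \ref{git}.

Put $k=k_1\cdots k_{n-1}$. Property {\bf c} gives
$$\nu_1\le ke'N,\qquad\nu_2\le kN,\qquad
\nu_3\le k\Big(2I_0+I_n+\sum_a(k_a-1)+1\Big)N .$$
Each of these is at most $k(2c+1)N$. Finally $k\le((c+1)/n)^n$, by the inequality of arithmetic and geometric means applied to $k_1,\dots,k_{n-1},1$.
\end{proof}

\subsubsection{Choosing the projection}\label{choice}
Fix the linear projection $\PP^n\dashrightarrow\PP^{n-1}$ that forgets the last coordinate.

\begin{prp}\label{tame}
After replacing $B$, there are a proper closed subset $\Gamma\subset\PP^n_K$, a dense open $U'\subset U$, and a finite \'etale morphism $U'\to\PP^n_K\setminus\Gamma$, such that
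\begin{enumerate}
\item $K(U)$ is tame over $K(\PP^n)$;
\item the function field of each component of $\Gamma$ that dominates $\PP^{n-1}$ is tame over $K(\PP^{n-1})$.
\end{enumerate}
\end{prp}

\begin{proof}
Let $f=(f_0,\dots,f_n)$ be a geometric point of $T$, and let $A\in\GL_{n+1}$ have rows numbered $0,\dots,n$. Then $W_1(Af)$ and $\nu_1(Af,y)$ depend on $A$ only through the span of rows $1,\dots,n$. This span is a point of $\PP^n$. For $i=2,3$ the corresponding objects depend only on the span of rows $1,\dots,n-1$. In these two cases we allow only matrices in which those rows have last entry $0$. The span is then a point of $\PP^{n-1}$.

Call $f$ {\em bad} if $\nu_i(Af,y)>P$ for some $i$, some allowed $A$ and some $y$. By {\bf d} and properness, the bad points form a closed cone. The span and the point $y\in\cY_\beta$ together vary in dimension at most $2n$. So by Proposition \ref{rare} the cone has codimension greater than $c-2n=b$ in each fiber of $T$.

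Let $H$ be the projective bundle of lines in $T$, and let $\mathcal B\subset H$ be the bad locus. Choose a proper closed subset $\mathcal B'\subset H$ such that every $f$ in the generic fiber outside $\mathcal B'$ lies in all the $T_i^\circ$ and has no common zero on $Y$.

We now cut $H$ down to a multisection. Suppose that the generic fiber of $H$ has positive dimension. Take a section of an ample line bundle that vanishes at no generic point of $H$, of $\mathcal B\cap H$, or of $\mathcal B'\cap H$. Let $H'$ be a component of its zero set that dominates $B$. Then $H'\not\subset\mathcal B'$. A point of $\mathcal B\cap H'$ is not a generic point of $\mathcal B\cap H$, so it has codimension $>b+1$ in $H$. Since $H$ is catenary, the point has codimension $>b$ in $H'$.

Repeating this, we reach an alteration of $B$ that meets $\mathcal B$ in codimension $>b$. So, after replacing $B$, we have a tuple $f$, defined locally up to a unit, that is nowhere bad. It gives a finite morphism $\pi:Y\to\PP^n_K$.

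Let $L=K(\PP^n)$, and let $O$ be a valuation ring of $\overline L$ centered on $B$. The generic point of $\PP^n$ extends to an $O$-point. We represent it by a matrix $A\in\GL_{n+1}(O\cap L)$. The generic fiber of $W_1(Af)$ is $\Spec\,(K(Y)\otimes_L\overline L)$, and $Af$ is generically in $T_1^\circ$. By {\bf c}, at most $P$ of its points specialize to any one point of $\PP(\cV)$.

In particular each point has multiplicity less than $p$, so $K(Y)/L$ is separable. The inertia group preserves specializations, so its orbits have fewer than $p$ elements. Hence the wild inertia group, which is a pro-$p$ group, acts trivially. Thus $K(Y)/L$ is tame. Since $\deg\psi<N$, assertion (1) follows.

The same argument applies over $K(\PP^{n-1})$ to $W_2(Af)$ and $W_3(Af)$. Here $Af$ is generically in $T_i^\circ$ because $f$ is, and $T_i^\circ$ is open. So the residue fields of these two finite $K(\PP^{n-1})$-schemes are tame.

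Let $\Gamma$ be the union of the images in $\PP^n$ of three sets: $D$, the divisor $J(f)=0$ in $\widehat Y$, and the subset of codimension $\ge2$ in Proposition \ref{albanese}(1). Then $U'=(\pi\psi)^{-1}(\PP^n\setminus\Gamma)$ is open in $U$ and finite \'etale over $\PP^n\setminus\Gamma$. If a component of $\Gamma$ dominates $\PP^{n-1}$, its generic point is the image of a point of $W_2(Af)$ or $W_3(Af)$. This gives (2).
\end{proof}

\subsection{The inductive step}
We finish the proof of Theorem \ref{models}. By Proposition \ref{tame}(1) and {\bf b}, it suffices to find a model of $\PP^n_K\setminus\Gamma$.

Let $L'/K(\PP^{n-1})$ be the compositum of the Galois closures of the fields in Proposition \ref{tame}(2). It is tame. After extending $K$ we may assume that $K$ is algebraically closed in $L'$. Let $G$ be the Galois group.

Write $\mathbb A^n=\mathbb A^{n-1}\times\mathbb A^1$. Choose a dense open $U_1\subset\mathbb A^{n-1}_K$ over which $L'$ defines a finite \'etale $G$-cover $U_1'$. Shrink $U_1$ so that the preimage of $\Gamma$, together with $0$, $1$ and $\infty$, is a union of $r$ disjoint sections of $U_1'\times\PP^1$.

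By induction $U_1$ has a model. By {\bf b} we obtain a $G$-equivariant model $S$ of $U_1'$, with inertia groups of order prime to the residue characteristics. The group $G$ acts freely on its interior. By {\bf a} we may assume that all cross-ratios $\rho$ of the sections are units on the interior.

Replace $S$ by the log blowup of the product of the fractional ideals $(1,\rho)$. This blowup is $G$-equivariant, and now each $\rho$ is a morphism to $\PP^1$. The cross-ratios define a finite morphism from $\overline M_{0,r}$ to a product of lines, and $S$ is normal. So we get a morphism $S\to\overline M_{0,r}$.

Let $M\to S$ be the resulting stable pointed curve. Let $\partial M$ be the union of the sections and the preimage of $\partial S$. Then $M$ is log smooth over $S$, and hence over $B$. The action of $G$ lifts to $M$, permuting the sections. It is free on the interior, and its inertia groups are subgroups of those on $S$.

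Theorem \ref{gabber} gives a quotient $M'/G$ that is projective and log smooth over $B$. The generic fiber of its interior maps birationally to $\PP^n_K\setminus\Gamma$. This is the required model. \qed

\subsection{Conclusion of proof}
We have to realize the combinatorial base change of Theorem \ref{polyhedral} by an alteration. The following lemma allows us to use any sufficiently ramified one. Its proof is a variant of the standard triangulation of dilated simplices (compare \cite[\S3]{alt}).

\begin{lem}\label{pullback}
Let $\Sigma'\to\Xi'$ be semistable, and let $\Xi_1\to\Xi'$ be any map from a regular complex. Then $\Sigma'\times_{\Xi'}\Xi_1$ has a projective subdivision that is semistable over $\Xi_1$.
\end{lem}

\begin{proof}
Each ray of a regular complex has a piecewise linear coordinate function. Denote these by $y_i$ on $\Xi'$ and by $z_k$ on $\Xi_1$. Let $x_{i1},x_{i2},\dots$ be the coordinates of the rays of $\Sigma'$ over the $i$-th ray of $\Xi'$. Then $y_i=\sum_jx_{ij}$, and $y_i=\sum_ka_{ik}z_k$ for some integers $a_{ik}\ge0$. Every cone of the fiber product is a face of the product of an orthant (from the rays mapping to $0$) with the cone
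$$\Big\{x,z\ge0\ :\ \sum_jx_{ij}=\sum_ka_{ik}z_k\ \text{ for all }i\Big\}.$$
It suffices to subdivide this cone.

Divide the interval $[0,y_i]$, in a fixed order, into $a_{ik}$ pieces of length $z_k$ for each $k$. Mark on it the proper partial sums $x_{i1}+\dots+x_{ij}$. First subdivide according to the piece in which each mark lies. Then, for each $k$, subdivide according to the order of the offsets of the marks lying in pieces of length $z_k$.

Both steps are projective. Each is given by the domains of linearity of a sum of absolute values of functions that are linear on the preceding cones. For the second step, use the functions $\max(0,\min(t-t_0,z_k))$, where $t$ is a mark and $t_0$ is the left end of a piece of length $z_k$.

A maximal cone of the result is a product over $k$ of cones $0\le w_1\le\dots\le w_m\le z_k$. The successive differences in these chains form a lattice basis, and those of the $k$-th chain add up to $z_k$. So these cones and their faces are semistable over $\Xi_1$.
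\end{proof}

We now prove Theorem \ref{main}. By Chow's lemma and a blowup, we may assume that $X$ is open in an integral closed subscheme $\overline X\subset\PP^m_B$, and that $Z$ is the support of a Cartier divisor. We may also assume that no homogeneous coordinate vanishes identically on $X$.

Let $U\subset X_K\setminus Z$ be the open set where all the coordinates are nonzero. Take a model $M$ of $U$, by Theorem \ref{models}. By {\bf a} we may assume that its interior maps to $X\setminus Z$, and that the ratios of the coordinates are units there. The log blowup of the fractional ideal generated by these ratios maps to $\overline X$. After more log blowups, $M$ is also regular with strict normal crossings boundary.

Apply Theorem \ref{polyhedral} to the map $\Sigma\to\Xi$ of the conical complexes of $M$ and $B$. Let $e$ be a common multiple of the lattice indices occurring in $\Xi'\to\Xi$. Modify $B$ according to the subdivision of $\Xi$. Then adjoin $e$-th roots of local equations of the components of $\partial B$, taken on a finite open cover of $B$, and normalize. Finally apply Theorem \ref{dejong}. We obtain a regular alteration $(B_1,\partial B_1)$ whose complex $\Xi_1$ maps to $\Xi$ through $\Xi'$.

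By Lemma \ref{pullback}, $\Sigma\times_\Xi\Xi_1$ has a projective subdivision that is semistable over $\Xi_1$. It induces a projective toroidal modification $M_1$ of the saturated base change of $M$ to $B_1$. The morphism $M_1\to B_1$ is log smooth and its map of cones is semistable. So $M_1$ is regular with strict normal crossings boundary, and $M_1\to B_1$ is semistable.

Let $X_1\subset M_1$ be the preimage of $X$. It is a projective modification of the main component of $X\times_BB_1$. The preimage of $Z$ is a divisor contained in $\partial X_1$, so it is a union of components of $\partial X_1$. \qed

\begin{rem}
The factor $(n+2)!$ in $P(n,b)$ comes from comparing $\deg\Delta\sim(n+1)^2\delta$ with $\dim V_0\sim\delta/n!$ in Proposition \ref{albanese}. No invariant of $X$ survives in that ratio, which is why the function $M$ of \cite{adj} can be replaced by a function of the dimensions. The other factors come from Proposition \ref{rare}, and allow for the special fibers of the projection.
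\end{rem}

\end{document}
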